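\documentclass[12pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[parfill]{parskip}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The sharp constant in the geometric rigidity estimate]{On the sharp constant in the geometric rigidity estimate in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the best constant in the Friesecke--James--M\"uller geometric rigidity estimate on $\R^3$. We prove that
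\[ \min_{R \in SO(3)} \int_{\R^3} |\nabla u - R|^2 \, dx \leq 3 \int_{\R^3} \dist(\nabla u, SO(3))^2 \, dx \]
and that the number $3$ cannot be lowered. In the plane, Lewicka and M\"uller showed that the best constant is $2$, the constant of Korn's inequality. The gap between the two values comes from a third-order term in the expansion of the rigidity quotient. We estimate this term sharply by truncating almost optimal maps through a family of convex obstacle problems.
\end{abstract}

\maketitle

\section{Introduction and main result}

For $n \geq 2$, the geometric rigidity estimate on $\R^n$ reads
\begin{equation}
\label{rigidity}
\min_{R \in SO(n)} \int_{\R^n} |\nabla u - R|^2 \, dx \leq C \int_{\R^n} \dist(\nabla u, SO(n))^2 \, dx.
\end{equation}
Here $u \in W^{1,2}_{\mathrm{loc}}(\R^n; \R^n)$ is any map for which the right side is finite, and matrices carry the Frobenius norm. Friesecke, James and M\"uller \cite{FrJaMu} proved this estimate on bounded Lipschitz domains, and it has become a basic tool of nonlinear elasticity. Their constant is the same for all balls, so \eqref{rigidity} follows by letting the radius tend to infinity. We denote by $C(n)$ the smallest admissible constant in \eqref{rigidity}.

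A lower bound on $C(n)$ comes from linearization. Let $u(x) = x + \eps v(x)$ with $v \in C_c^\infty$, and let $e(v)$ be the symmetric part of $\nabla v$. As $\eps \to 0$, \eqref{rigidity} turns into Korn's inequality. Since $2 \int |e(v)|^2 = \int |\nabla v|^2 + \int (\dv v)^2$, divergence-free fields give
\begin{equation}
\label{korn bound}
C(n) \geq 2.
\end{equation}

The problem of finding $C(n)$ was taken up by Lewicka and M\"uller \cite{LeMu}, who write $\kappa_{nl}(\R^n)$ for $\sqrt{C(n)}$. They proved that $C(2) = 2$. Their argument rests on the splitting of $2 \times 2$ matrices into conformal and anticonformal parts, and they left the case $n > 2$ open. To our knowledge, $C(n)$ has not been determined for any $n \geq 3$.

Our result solves this problem in the physical dimension.

\begin{theorem}
\label{theorem main}
We have
\[ C(3) = 3. \]
The constant $3$ remains optimal among smooth maps which coincide with the identity outside a ball.
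\end{theorem}

Theorem \ref{theorem main} also has a mechanical meaning. By \eqref{W and quotient} below, it says that the Biot energy $\dist(\cdot, SO(3))^2$ is quasiconvex at the matrix $tI$, $t > 0$, if and only if $t \geq \frac23$. Linear stability persists down to $t = \frac12$, so it does not predict the failure of quasiconvexity under uniform compression. We refer to \cite{Do} for the relaxation of this energy, and to \cite{MaEtAl} for the planar case.

That $C(3)$ exceeds $2$ is already suggested by an idea of K\"onig \cite{Ko}. He showed that the Bianchi--Egnell constant differs from its linearized value by expanding the quotient to third order. The new term is the integral of the cube of a spherical harmonic of degree two, which vanishes on $\Sph^1$, but need not vanish on $\Sph^2$. The same invariant appears here. Let $u(x) = x + v(x)$ with $v$ smooth and compactly supported or periodic, and let $\gamma_i = \sigma_i - 1$, where $\sigma_1, \sigma_2, \sigma_3$ are the signed singular values of $\nabla u$. Since $\nabla u - I$ and $\det \nabla u - 1$ have integral zero,
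\begin{equation}
\label{third order}
\int |\nabla u - I|^2 = 2 \int \dist(\nabla u, SO(3))^2 - \int (\gamma_1 + \gamma_2 + \gamma_3)^2 - 2 \int \gamma_1 \gamma_2 \gamma_3.
\end{equation}
The last term has no counterpart in the plane. For $u(x) = x + \eps v(x)$ with $\dv v = 0$, the rigidity quotient therefore equals
\[ 2 - 2 \eps \, \frac{\int \det e(v)}{\int |e(v)|^2} + O(\eps^2). \]
For a traceless symmetric matrix $S$, the determinant is $\frac{35}{8}$ times the mean over $\Sph^2$ of the cube of the harmonic $\omega \cdot S \omega$. The correction does not vanish in general. For instance, $\det e(v)$ has mean $\frac18$ for the periodic field
\[ v = (\sin x_1 \cos x_2, \ -\cos x_1 \sin x_2, \ \cos x_1 + \cos 2x_1 \cos x_2). \]

As in \cite{Ko}, a choice of the sign of $\eps$ now beats the linearized constant. The additional feature of \eqref{third order} is that it has no remainder. Finding $C(3)$ thus amounts to estimating the cubic term sharply at all amplitudes, and most of this paper is devoted to that estimate.

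Our proof uses several ideas from other sources. Our test functions are a variant of the sphere assemblages of Hashin \cite{Ha} and Schulgasser \cite{Sc}. The method of truncating the Jacobian and integrating over the truncation level comes from work on Burkholder's functional and Iwaniec's conjecture \cite{Sv, BaMo}; see \cite{AgEtAl} for the recent solution of that conjecture. Our truncation is a gradient-constrained relative of partial balayage \cite{GuSa}. We recall the use of such obstacle problems in place of a Calder\'on--Zygmund decomposition from \cite{OuSpSt}. No result of these papers is used in the proofs.

We finally note that our argument is specific to $n = 3$. It leaves open the value of $C(n)$ for $n \geq 4$, and also whether $C(3)$ is attained.

\section{Proof of Theorem \ref{theorem main}}

We first restate the problem in terms of a single integrand and isolate its cubic part. We then give three propositions and deduce the theorem from them. The propositions are proved in Sections \ref{section analysis} and \ref{section algebra}.

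We write $F : G = \tr(F^T G)$ and $\T = \R^3 / \mathbb Z^3$. Every $F \in \R^{3 \times 3}$ has the form $O_1 \diag(\sigma(F)) O_2$ with $O_1, O_2 \in SO(3)$ and $|\sigma_1| \leq \sigma_2 \leq \sigma_3$. The signed singular values $\sigma(F) = (\sigma_1, \sigma_2, \sigma_3)$ are unique and depend continuously on $F$. They satisfy the signed von Neumann inequality \cite{MiTh}
\begin{equation}
\label{von neumann}
F : G \leq \sigma(F) \cdot \sigma(G).
\end{equation}
In particular,
\[ N(F) := \max_{R \in SO(3)} R : F = \sigma_1 + \sigma_2 + \sigma_3, \qquad \dist(F, SO(3))^2 = |F|^2 - 2N(F) + 3. \]

Our integrand is
\[ W(F) := |F|^2 - 3 N(F) = \tfrac94 \dist(\tfrac23 F, SO(3))^2 - \tfrac{27}{4}. \]
For $v \in C_c^\infty(\R^3; \R^3)$ and $\tau > 0$, the relation $\int \nabla v = 0$ gives
\begin{equation}
\label{W and quotient}
\begin{split}
&\frac{2}{\tau} \int_{\R^3} \big( W(\tau I + \tau \nabla v) - W(\tau I) \big) \, dx \\
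&\qquad = 3 \int_{\R^3} \dist(I + \nabla v, SO(3))^2 \, dx - (3 - 2\tau) \int_{\R^3} |\nabla v|^2 \, dx.
\end{split}
\end{equation}

Let $QW$ be the quasiconvex envelope of $W$. We use the following standard facts \cite[Chapters 5 and 6]{Da}, which apply because $W$ is continuous, bounded below and of quadratic growth. For any ball or cube $\Omega$,
\[ QW(F) = \inf_v \frac{1}{|\Omega|} \int_\Omega W(F + \nabla v) \, dx, \]
where $v$ may range over $C_c^\infty(\Omega; \R^3)$ or over $W^{1,2}_0(\Omega; \R^3)$. Moreover, $QW \leq W$ is continuous and convex along rank-one lines, and $\int_\T QW(F + \nabla v) \geq QW(F)$ for all $v \in W^{1,2}(\T; \R^3)$. Like $W$, it is invariant under multiplication by rotations on either side.

It is convenient to describe $F$ through
\[ f = (f_1, f_2, f_3) := \sigma(-F) = (-\sigma_1, \sigma_2, \sigma_3). \]
Let $S_1, S_2, S_3$ be the elementary symmetric functions of $f$, and set
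\begin{gather*}
s := \frac{f_2 + f_3}{2}, \qquad d := f_3 - f_2, \qquad k := s - f_1 \in [0, 2s], \\
\Delta := (k-2)^2 + \tfrac34 d^2, \qquad \Pi(\lambda) := (f_1 - \lambda)(f_2 - \lambda)(f_3 - \lambda).
\end{gather*}
Then
\begin{equation}
\label{elementary}
\begin{gathered}
\det F = -S_3, \qquad N(F) = S_1 - 2 f_1, \\
S_1 - 3 f_1 = 2k, \qquad |F|^2 - S_2 = k^2 + \tfrac34 d^2.
\end{gathered}
\end{equation}
These relations yield the form of the third-order expansion with which we shall work:
\begin{equation}
\label{cubic}
\mathcal D(F) := W(F) + \det F + 5 = \Delta - \Pi(1).
\end{equation}
The quadratic term $\Delta$ vanishes along the curve $f = (s-2, s, s)$. On this curve only the cubic term $-\Pi(1) = (3-s)(s-1)^2$ is left, and it changes sign.

The first proposition provides the test functions. For $k = 2$ their gradients stay on this curve.

\begin{proposition}
\label{proposition test}
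For every $F \in \R^{3 \times 3}$ we have $QW(F) \leq W(F) - (2-k)_+^2$.
\end{proposition}

The second proposition produces integral inequalities for the minimizers of $\int_\T (|F|^2 - 3R : F)$ with a given field of rotations $R$. Let $\mathbb P$ be the orthogonal projection of $L^2(\T; \R^{3 \times 3})$ onto $\{\nabla v : v \in W^{1,2}(\T; \R^3)\}$. It is composed of Riesz transforms, hence bounded on $L^4$.

\begin{proposition}
\label{proposition truncation}
Let $K \subset \R^{3 \times 3}$ be compact and convex with $I \in K$. For $c_1 \geq 0$ and $c_2, c_3, c_4 \in \R$, let
\[ q(F, R, G) := (F - G) : \big( c_1 G + c_2 \cof G + c_3 (\tfrac32 R - F) \big) + c_4 (\det F - \det G) \]
and
\begin{equation}
\label{p definition}
p(F, R) := \begin{cases} \max_{G \in \partial K} q(F, R, G) & \text{if } F \notin K, \\ \big( \max_{G \in \partial K} q(F, R, G) \big)_+ & \text{if } F \in K. \end{cases}
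\end{equation}
If $R : \T \to SO(3)$ is measurable and $F = I + \frac32 \mathbb P R$, then $\int_\T p(F, R) \, dx \geq 0$.
\end{proposition}

We apply this to a family of pairs $(K_\lambda, q_\lambda)$ indexed by $\lambda \geq 1$. For $1 \leq \lambda < \frac43$ we take
\begin{align*}
K_\lambda &:= \{ G : N(-G) \leq 3 \lambda \}, \\
q_\lambda &:= \frac{\lambda + 1}{2} \Big( (F - G) : \big( \tfrac12 G + \tfrac32 R - F \big) - \frac{\lambda - 1}{2 \lambda^2} (\det F - \det G) \Big).
\end{align*}
For $\lambda \geq \frac43$ we use the set
\[ \mathcal E := \{ (n_2 \cdot n_3, \ n_3 \cdot n_1, \ n_1 \cdot n_2) : n_1, n_2, n_3 \in \Sph^2 \} \subset \R^3 \]
and, with $B := \frac{49}{36}$, we take
\begin{align*}
K_\lambda &:= \{ G : \sigma(G) \in 2 \lambda \mathcal E \}, \\
q_\lambda &:= \frac{B}{\lambda^2} \Big( \tfrac12 (F - G) : (\lambda G - \cof G) + \det F - \det G \Big).
\end{align*}
Let $p_\lambda$ be the function \eqref{p definition} associated with $(K_\lambda, q_\lambda)$, and set
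\[ P(F, R) := \int_1^\infty p_\lambda(F, R) \, d\lambda. \]
The coefficients are chosen so that $P$ reproduces the cubic term along the curve above. The third proposition says that the error made away from the curve is absorbed by $\Delta$.

\begin{proposition}
\label{proposition pointwise}
\begin{enumerate}
\item[(a)] Each $K_\lambda$ is compact and convex and contains $I$. The function $P$ is upper semicontinuous on $\R^{3 \times 3} \times SO(3)$, and $\int_1^\infty |p_\lambda(F, R)| \, d\lambda \leq C (1 + |F|)^3$.
\item[(b)] If $R : F = N(F)$ and $k \geq 2$, then $P(F, R) \leq \mathcal D(F)$.
\end{enumerate}
\end{proposition}

With these three statements at hand, we turn to the theorem.

\begin{proof}[Proof of Theorem \ref{theorem main}]
\emph{The lower bound.} For $0 < \tau < 1$, the matrix $\tau I$ has $k = 2\tau < 2$. Hence $QW(\tau I) < W(\tau I)$ by Proposition \ref{proposition test}. By \eqref{W and quotient}, there is $v \in C_c^\infty(\R^3; \R^3)$ with
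\[ \int_{\R^3} |\nabla v|^2 \, dx > \frac{3}{3 - 2\tau} \int_{\R^3} \dist(I + \nabla v, SO(3))^2 \, dx. \]
For $u(x) = x + v(x)$, the only rotation which makes the left side of \eqref{rigidity} finite is $I$. Letting $\tau \to 1$, we obtain $C(3) \geq 3$, as well as the last assertion of the theorem.

\emph{The upper bound.} Let $u$ be admissible in \eqref{rigidity}. Since \eqref{rigidity} holds with some constant, we may assume after a rotation that $\nabla u - I \in L^2$. Then $\nabla u - I$ is an $L^2$ limit of gradients of fields in $C_c^\infty$, and the distance to $SO(3)$ is Lipschitz. By \eqref{W and quotient} with $\tau = 1$, it therefore suffices to prove
\begin{equation}
\label{goal}
QW(I) \geq W(I) = -6.
\end{equation}

Choose $v_j \in C_c^\infty((0,1)^3; \R^3)$, extended periodically, with $\int_\T W(I + \nabla v_j) \leq QW(I) + \frac1j$. Choose measurable maps $R_j : \T \to SO(3)$ with $R_j : (I + \nabla v_j) = N(I + \nabla v_j)$, and set $F_j := I + \frac32 \mathbb P R_j$. The $F_j$ are bounded in $L^4$. Since $F_j$ minimizes $\int_\T (|F|^2 - 3 R_j : F)$ among all fields $F = I + \nabla v$, we have
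\begin{equation}
\label{chain}
QW(I) \leq \int_\T QW(F_j) \leq \int_\T W(F_j) \leq \int_\T (|F_j|^2 - 3 R_j : F_j) \leq QW(I) + \frac1j.
\end{equation}
Consider the continuous nonnegative function
\[ \delta(F, R) := (2 - k)_+^2 + 3 (N(F) - R : F). \]
By \eqref{chain} and Proposition \ref{proposition test}, $\int_\T \delta(F_j, R_j) \leq \frac1j$.

By Proposition \ref{proposition pointwise}, the function $\mathcal D - P$ is lower semicontinuous, has at most cubic growth, and is nonnegative where $\delta = 0$. Hence for every $\theta > 0$ there is $C_\theta$ such that
\begin{equation}
\label{approximate}
\mathcal D(F) \geq P(F, R) - \theta (1 + |F|^4) - C_\theta \, \delta(F, R) \qquad \text{for all } (F, R).
\end{equation}
Indeed, for $|F|$ larger than some $M = M(\theta)$ this follows from the growth bound. The set where $|F| \leq M$ and $\mathcal D - P \leq -\theta$ is compact, and $\delta$ has a positive lower bound on it.

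Proposition \ref{proposition truncation} and Fubini's theorem give $\int_\T P(F_j, R_j) \geq 0$. Moreover $\int_\T \det F_j = 1$. Integrating \eqref{approximate} and using \eqref{chain}, we find
\[ QW(I) + 6 + \frac1j \geq \int_\T \mathcal D(F_j) \, dx \geq - C \theta - \frac{C_\theta}{j}, \]
with $C$ independent of $j$ and $\theta$. Letting first $j \to \infty$ and then $\theta \to 0$ proves \eqref{goal}.
\end{proof}

\section{Proofs of Propositions \ref{proposition test} and \ref{proposition truncation}}
\label{section analysis}

\begin{proof}[Proof of Proposition \ref{proposition test}]
Let $J = \diag(-1, 1, 1)$. On the unit ball, with $r = |x|$ and $\omega = x/r$, consider
\[ w(x) := -2 (\log r) \, J x, \qquad R(x) := J (I - 2 \omega \otimes \omega) \in SO(3). \]
Then $w \in W^{1,2}_0$ and $\nabla w = -2 J ((\log r) I + \omega \otimes \omega)$. Hence
\[ |\nabla w|^2 = 4 (3 \log^2 r + 2 \log r + 1), \qquad R : \nabla w = 2 - 2 \log r. \]
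The means of $\log r$ and $\log^2 r$ over the ball are $-\frac13$ and $\frac29$. Thus the means of $|\nabla w|^2$, $R : \nabla w$ and $R$ are $4$, $\frac83$ and $\frac13 J$, respectively. Since $W(H) \leq |H|^2 - 3 R : H$ for every $H$ and every rotation $R$, we obtain
\begin{equation}
\label{ball}
QW(H) \leq |H|^2 - J : H - 4 \qquad \text{for all } H \in \R^{3 \times 3}.
\end{equation}

To prove the proposition, we may assume that $F = \diag(\sigma_1, \sigma_2, \sigma_3)$ and $k < 2$. For $\theta \in [0,1]$, we write $F = (1 - \theta) F^+ + \theta F^-$ with the rank-one connected matrices
\[ F^+ := F + \diag(2\theta, 0, 0), \qquad F^- := F - \diag(2 - 2\theta, 0, 0). \]
Rank-one convexity, the bound $QW(F^+) \leq |F^+|^2 - 3 \tr F^+$ and \eqref{ball} give
\begin{align*}
QW(F) &\leq (1 - \theta) \big( |F^+|^2 - 3 \tr F^+ \big) + \theta \big( |F^-|^2 - J : F^- - 4 \big) \\
&= W(F) - 4 \theta (2 - k) + 4 \theta^2.
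\end{align*}
The choice $\theta = 1 - \frac k2$ yields the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition truncation}]
Write $F = I + \nabla v$ with $v \in W^{1,4}(\T; \R^3)$, and let $\pi$ be the nearest point projection onto $K$. For $\eps > 0$, let $w \in W^{1,4}(\T; \R^3)$ minimize the convex and coercive functional
\[ \frac12 \int_\T |w - v|^2 \, dx + \frac{1}{4\eps} \int_\T \dist(I + \nabla w, K)^4 \, dx. \]
Set
\[ G := I + \nabla w, \qquad a := G - \pi(G), \qquad \Lambda := \eps^{-1} |a|^2 a. \]
Since $I \in K$, comparison with $w = 0$ gives $\|a\|_4^4 \leq 2 \eps \|v\|_2^2$. The Euler--Lagrange equation is $w - v = \dv \Lambda$.

For a function $g$ and $h \in \R^3$, write $g_h = g(\cdot + h)$ and $D_h g = g_h - g$. We apply $D_h$ to the equation and test with $D_h w$. This gives
\begin{equation}
\label{differences}
\|D_h w\|_2^2 + \int_\T D_h \Lambda : D_h G \, dx = \int_\T D_h v \cdot D_h w \, dx.
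\end{equation}
By the convexity of $K$, we have $a_h : D_h \pi(G) \geq 0$ and $a : D_h \pi(G) \leq 0$. Therefore
\[ \eps \, D_h \Lambda : D_h G \geq (|a_h|^2 a_h - |a|^2 a) : (a_h - a) \geq \tfrac14 (|a_h| + |a|)^2 |D_h a|^2. \]

We draw two conclusions. First, we drop the nonnegative integral in \eqref{differences} and let $h \to 0$ along the coordinate axes. This gives $\|\nabla w\|_2^2 \leq \int_\T \nabla v : \nabla w$, that is,
\begin{equation}
\label{kato}
\int_\T (F - G) : G \, dx \geq 0.
\end{equation}
Second, \eqref{differences} shows that $(|a_h| + |a|) |D_h a|$ is $O(|h|)$ in $L^2$, for fixed $\eps$. We have $\eps |D_h \Lambda| \leq C (|a_h| + |a|)^2 |D_h a|$ and $a \in L^4$. So H\"older's inequality gives $\|D_h \Lambda\|_{4/3} = O(|h|)$, and $\Lambda \in W^{1, 4/3}$.

The gradient of a Sobolev function vanishes almost everywhere on its zero set. Applied to $\Lambda$, this shows that $w = v$ almost everywhere on $\{\Lambda = 0\} = \{G \in K\}$. Applied to $w - v$, it then shows that
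\begin{equation}
\label{coincidence}
G = F \qquad \text{almost everywhere on } \{G \in K\}.
\end{equation}

The fields $\cof G$ and $\frac32 R - F$ are orthogonal to periodic gradients, and $\det F$ and $\det G$ both have integral $1$. Together with \eqref{kato}, this gives $\int_\T q(F, R, G) \geq 0$.

On $\{G \in K\}$, we have $F \in K$ and $q(F, R, G) = 0 \leq p(F, R)$ by \eqref{coincidence}. On the complement, $\pi(G) \in \partial K$. As $q$ is a polynomial of degree at most three, it follows that
\[ q(F, R, G) \leq p(F, R) + C |a| (1 + |F| + |a|)^2 \]
almost everywhere on $\T$, with $C$ independent of $\eps$. We integrate and let $\eps \to 0$. Since $F \in L^4$ and $a \to 0$ in $L^4$, the claim follows.
\end{proof}

\section{Proof of Proposition \ref{proposition pointwise}}
\label{section algebra}

In both ranges of $\lambda$ we compare $q_\lambda$ with the derivative of the continuous function
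\[ \varphi(\lambda) := A(\lambda) \Pi(\lambda), \qquad A(\lambda) := \begin{cases} \frac{(\lambda + 1)^2}{4 \lambda} & \text{if } 1 \leq \lambda \leq \frac43, \\[2pt] \frac{B}{\lambda} & \text{if } \lambda \geq \frac43. \end{cases} \]
We note that $A(1) = 1$, that $A(\lambda) \leq B / \lambda$ for all $\lambda \geq 1$, and that
\begin{equation}
\label{g definition}
\Pi'(\lambda) = -S_2 + 2 \lambda S_1 - 3 \lambda^2, \qquad \lambda \Pi'(\lambda) - \Pi(\lambda) = \lambda^2 S_1 - 2 \lambda^3 - S_3.
\end{equation}
We also set
\[ \eta := \begin{cases} \dfrac{S_2^2}{2 |S_3|} & \text{if } f_1 < 0 \text{ and } S_2 < 0, \\[4pt] 0 & \text{otherwise.} \end{cases} \]

\begin{proof}[Proof of Proposition \ref{proposition pointwise}]
\emph{Step 1. The set $\mathcal E$.} The points of $\mathcal E$ are the off-diagonal entries of the positive semidefinite $3 \times 3$ matrices with unit diagonal. Thus $\mathcal E$ is compact and convex, and it is invariant under permutations and under changing two signs. It contains $(t,t,t)$ for $0 \leq t \leq 1$, as well as the ball of radius $\frac12$ about the origin. A boundary point corresponds to a singular matrix, that is, to coplanar vectors $n_i$. It therefore has the form
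\begin{equation}
\label{boundary E}
t = (\cos \alpha_1, \cos \alpha_2, \cos \alpha_3) \quad \text{with} \quad \alpha_1 + \alpha_2 + \alpha_3 = 0,
\end{equation}
and satisfies $|t|^2 - 2 t_1 t_2 t_3 = 1$. Conversely, every point \eqref{boundary E} lies in $\mathcal E$.

We claim that
\begin{equation}
\label{support E}
f \cdot t \leq S_1 + \eta \qquad \text{for all } t \in \mathcal E.
\end{equation}
This is clear if $f_1 \geq 0$, so let $b := -f_1 > 0$. If $S_2 \geq 0$, then $b (f_2^{-1} + f_3^{-1}) \leq 1$. By the Cauchy--Schwarz inequality,
\[ b \, |n_2 - n_3|^2 \leq f_2 |n_3 - n_1|^2 + f_3 |n_1 - n_2|^2, \]
which is $f \cdot t \leq S_1$. If $S_2 < 0$, choose $\beta_i > 0$ with $\beta_2 \beta_3 = b$, $\beta_3 \beta_1 = f_2$ and $\beta_1 \beta_2 = f_3$. Expanding $|\beta_1 n_1 - \beta_2 n_2 - \beta_3 n_3|^2 \geq 0$ gives
\[ f \cdot t \leq \frac{\beta_1^2 + \beta_2^2 + \beta_3^2}{2} = \frac{S_2^2 - 2 S_1 S_3}{2 |S_3|} = S_1 + \eta. \]
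This proves \eqref{support E}.

Let $\lambda \geq \frac43$. The set $K_\lambda$ is compact and contains $I$ and $\{|G| \leq \lambda\}$. To see that it is convex, let $H = O_1 \diag(\sigma(H)) O_2 \notin K_\lambda$. Choose $\xi \in \R^3$ with $\xi \cdot \sigma(H) > \max_{t \in 2\lambda \mathcal E} \xi \cdot t$. By \eqref{von neumann} and the symmetries of $\mathcal E$, this maximum bounds the linear form $G \mapsto (O_1 \diag(\xi) O_2) : G$ on $K_\lambda$. So the form separates $H$ from $K_\lambda$, and $K_\lambda$ is an intersection of half-spaces.

For $\lambda < \frac43$, the set $K_\lambda$ is convex because $N$ is convex. It is compact because $N \geq \sigma_3$, and it contains $I$ because $N(-I) = 1$. In both ranges,
\begin{equation}
\label{K inclusion}
F \in K_\lambda \quad \Longrightarrow \quad \lambda \geq m := \tfrac13 S_1.
\end{equation}
For $\lambda < \frac43$ this is the definition. For $\lambda \geq \frac43$ it follows from \eqref{support E} for the vector $(-1,1,1)$, for which the right side equals $\frac32$.

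\emph{Step 2. The range $\lambda \geq \frac43$.} Let $G \in \partial K_\lambda$ and put $H := \frac{1}{2\lambda^2}(\lambda G - \cof G)$. Then $\sigma(G) = 2 \lambda t$ with $t$ as in \eqref{boundary E}, and so $\lambda |G|^2 - \det G = 4 \lambda^3$. Since $G : \cof G = 3 \det G$, we get
\[ \frac{\lambda^2}{B} \, q_\lambda = \lambda^2 F : H - 2 \lambda^3 - S_3. \]
In the frames which diagonalize $G$, the matrix $-H$ is diagonal. For $\{i,j,l\} = \{1,2,3\}$, its $i$-th entry is
\[ 2 \cos \alpha_j \cos \alpha_l - \cos \alpha_i = \cos(\alpha_j - \alpha_l). \]
These entries form another point of type \eqref{boundary E}, so $\sigma(-H) \in \mathcal E$. By \eqref{von neumann} and \eqref{support E}, $F : H = (-F) : (-H) \leq S_1 + \eta$. In view of \eqref{g definition}, we have shown for all $(F, R)$ that
\begin{equation}
\label{high}
\max_{G \in \partial K_\lambda} q_\lambda \leq B \Big( S_1 + \eta - 2 \lambda - \frac{S_3}{\lambda^2} \Big) = \varphi'(\lambda) + B \eta \qquad (\lambda > \tfrac43).
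\end{equation}

Suppose now that $\eta > 0$. With $b = -f_1 \in (0, f_2]$, we have
\[ 0 < -S_2 = 2sb - s^2 + \tfrac14 d^2 = b f_2 - (f_2 - b) f_3 \leq b f_2. \]
Consequently
\begin{equation}
\label{eta bounds}
\eta \leq \frac{-S_2}{2 f_3} \leq b - \frac{f_2}{2} \leq \frac b2.
\end{equation}
We claim that
\begin{equation}
\label{threshold}
S_1 + \eta - 2 \lambda - \frac{S_3}{\lambda^2} \leq 0 \qquad \text{for } \lambda \geq \lambda_0 := s + \frac{\eta}{3}.
\end{equation}
The left side decreases in $\lambda$, because $S_3 < 0$. Its value at $\lambda_0$, multiplied by $\lambda_0^2$, is
\[ \lambda_0^2 \eta - (\lambda_0 - s) \big( 2 \lambda_0^2 + b (\lambda_0 + s) \big) - \frac{b d^2}{4} = \frac{\eta}{3} \big( \lambda_0^2 - b (\lambda_0 + s) \big) - \frac{b d^2}{4}. \]
By \eqref{eta bounds} and $s \leq f_3$,
\[ \lambda_0^2 - b (\lambda_0 + s) = \frac{d^2}{4} + S_2 + \frac{\eta}{3} \Big( 2s + \frac{\eta}{3} - b \Big) \leq \frac{d^2}{4}. \]
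Since $\eta / 3 \leq b$, this proves \eqref{threshold}.

We can now complete the proof of part (a). By \eqref{eta bounds}, $\eta \leq |F| / 2$ for every $F$. So if $\lambda > \max\{\frac43, 2|F|\}$, the right side of \eqref{high} is negative and $F \in K_\lambda$, whence $p_\lambda = 0$. In general, $|p_\lambda| \leq C \lambda^{-2} (\lambda + |F|)^3$. These two facts give the bound in (a). Each $p_\lambda$ is upper semicontinuous because $K_\lambda$ is closed, and Fatou's lemma carries this over to $P$.

\emph{Step 3. The range $1 \leq \lambda < \frac43$.} From now on we assume that $R : F = N(F)$ and $k \geq 2$. In particular $s \geq 1$.

Since $R$ maximizes $R : F$, the matrix $R^T F$ is symmetric. Comparing with rotations by the angle $\pi$ about its eigenvectors, we see that the sum of any two eigenvalues is nonnegative. Hence its eigenvalues are $\sigma_1, \sigma_2, \sigma_3$. Up to rotations on both sides, $R - F$ is therefore the diagonal matrix with entries
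\[ z := (f_1 + 1, \ f_2 - 1, \ f_3 - 1). \]
The pairwise sums of these entries are nonnegative, so $\sigma(R - F)$ is a rearrangement of $z$. The entries of $z$ add up to $S_1 - 1$, and the component of $z$ orthogonal to $(1,1,1)$ has squared length $\frac23 \Delta$.

Let $G \in \partial K_\lambda$ and write $\sigma(-G) = (\lambda, \lambda, \lambda) + y$. Then $y_1 + y_2 + y_3 = 0$. Also $y_i \leq 2 \lambda$, because the pairwise sums of $\sigma(-G)$ are nonnegative. By \eqref{von neumann},
\[ (F - R) : G \leq \lambda (S_1 - 1) + \sqrt{\tfrac23 \Delta} \, |y|. \]
If $y_1 y_2 y_3 < 0$, then $y_2, y_3 \in (0, 2\lambda]$ and
\[ - y_1 y_2 y_3 = y_2 y_3 (y_2 + y_3) \leq 4 \lambda y_2 y_3 \leq \tfrac23 \lambda |y|^2. \]
Thus in all cases
\[ |G|^2 = 3 \lambda^2 + |y|^2, \qquad \det G = -\lambda^3 + \tfrac12 \lambda |y|^2 - y_1 y_2 y_3 \leq -\lambda^3 + \tfrac76 \lambda |y|^2. \]
We insert these bounds into
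\[ \frac{2 q_\lambda}{\lambda + 1} = \tfrac32 (F - R) : G - \tfrac12 |G|^2 + \tfrac32 N(F) - |F|^2 + \frac{\lambda - 1}{2 \lambda^2} (\det G + S_3). \]
The terms which contain $y$ contribute at most
\[ \tfrac32 \sqrt{\tfrac23 \Delta} \, |y| - \frac{7 - \lambda}{12 \lambda} |y|^2 \leq \frac{9 \lambda}{2 (7 - \lambda)} \Delta. \]
By \eqref{elementary} and \eqref{g definition}, the remaining terms equal
\begin{align*}
&\tfrac32 \lambda (S_1 - 1) - \tfrac32 \lambda^2 + \tfrac32 N(F) - |F|^2 + \frac{\lambda - 1}{2 \lambda^2} (S_3 - \lambda^3) \\
&\qquad = \Pi' - \frac{\lambda - 1}{2 \lambda^2} (\lambda \Pi' - \Pi) - 2 (k - 2) - \Delta \\
&\qquad = \frac{2 \varphi'(\lambda)}{\lambda + 1} - 2 (k-2) - \Delta.
\end{align*}
Using $k \geq 2$, we conclude that
\begin{equation}
\label{low}
\max_{G \in \partial K_\lambda} q_\lambda \leq \varphi'(\lambda) + \rho(\lambda) \Delta, \qquad \rho(\lambda) := \frac{(\lambda + 1)(11 \lambda - 14)_+}{4 (7 - \lambda)}.
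\end{equation}
The function $\rho$ vanishes for $\lambda \leq \frac{14}{11}$ and is at most $\frac{7}{102}$ up to $\frac43$. Hence $\int_1^{4/3} \rho \leq \frac{2}{33} \cdot \frac{7}{102} < \frac{1}{200}$.

\emph{Step 4. Integration in $\lambda$.} Let $m' := \max\{1, m\}$. By \eqref{K inclusion}, the positive part in \eqref{p definition} is taken only when $\lambda \geq m$. Moreover $m \leq s \leq \lambda_0$. Therefore \eqref{high}, \eqref{threshold} and \eqref{low} give
\begin{equation}
\label{P bound}
P \leq \int_1^{m'} \varphi' \, d\lambda + \int_{m'}^\infty (\varphi')_+ \, d\lambda + B \eta \Big( s + \frac{\eta}{3} - \frac43 \Big)_+ + \frac{\Delta}{200}.
\end{equation}

Let us check that on $(m', \infty)$ the derivative $\varphi'$ is first nonnegative and then nonpositive. We have
\[ \frac{\varphi'}{\varphi} = \sum_{i=1}^3 \frac{1}{\lambda - f_i} + \frac{A'}{A}, \qquad \frac{A'}{A} = \frac{2}{\lambda + 1} \mathbf 1_{\{\lambda < 4/3\}} - \frac1\lambda \in \Big[ -\frac1\lambda, \frac{1}{2\lambda} \Big]. \]
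Let $\lambda > m'$, so that $\lambda > f_1$. There are three cases.
\begin{itemize}
\item If $\lambda < f_2$, then $\varphi < 0$. From $3 \lambda > S_1 \geq f_3$ we get $\lambda - f_1 \geq f_3 - \lambda$ and $2 \lambda \geq f_2 - \lambda$. Hence $\varphi' / \varphi \leq 0$, and $\varphi' \geq 0$.
\item If $f_2 < \lambda < f_3$, then $\varphi > 0$. Here $\varphi' / \varphi$ is decreasing, because $\frac{1}{\lambda - f_2} - \frac1\lambda$ is nonincreasing for $f_2 \geq 0$.
\item If $\lambda > f_3$, then $\varphi < 0$ and $\varphi' / \varphi \geq 0$. Hence $\varphi' \leq 0$.
\end{itemize}
So the two integrals in \eqref{P bound} add up to $\varphi(\nu) - \Pi(1)$ for some $\nu \geq m'$. If $\nu \notin (f_2, f_3)$, then $\varphi(\nu) \leq 0$. Otherwise $\nu - f_1 \leq 2 \nu$. In either case,
\[ \varphi(\nu) \leq \frac{B}{\nu} \cdot 2\nu \cdot \frac{d^2}{4} = \frac{B d^2}{2}. \]

It remains to estimate the third term in \eqref{P bound} when $\eta > 0$. Put $\zeta := k - 2 + \frac d4$. Since $b = k - s$ and $f_2 = s - \frac d2$, the bound $\eta \leq b - \frac{f_2}{2}$ in \eqref{eta bounds} reads $s - \frac43 \leq \frac23 (\zeta - \eta)$. Thus
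\[ \eta \Big( s + \frac{\eta}{3} - \frac43 \Big)_+ \leq \frac{\eta \, (2 \zeta - \eta)_+}{3} \leq \frac{\zeta^2}{3} \leq \frac23 (k-2)^2 + \frac{d^2}{24}. \]
Recalling that $B = \frac{49}{36}$, we arrive at
\begin{align*}
P &\leq -\Pi(1) + \frac{49}{54} (k-2)^2 + \frac{637}{864} d^2 + \frac{\Delta}{200} \\
&\leq -\Pi(1) + \Big( \frac{637}{648} + \frac{1}{200} \Big) \Delta \leq \Delta - \Pi(1).
\end{align*}
By \eqref{cubic}, the right side is $\mathcal D(F)$. This proves part (b).
\end{proof}

\end{document}
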